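\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\bk}{\mathbf k}
\newcommand{\bv}{\mathbf v}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Vortex filaments in the dilute Bose gas]
{On the vortex filament conjecture for the dilute Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

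\begin{abstract}
We derive the binormal flow of quantised vortex filaments directly from the
Schr\"odinger equation for $N$ bosons with a short-range repulsive
interaction. The healing length $\epsilon$ tends to zero, and $N$ need only
exceed a fixed power of $1/\epsilon$. Every bosonic state whose vorticity and
energy are asymptotically those of a smooth closed filament is shown to carry
this filament along the binormal flow for as long as it stays embedded. For
arbitrary states with logarithmic excitation energy per particle, we obtain a
weak form of the same law for all times. The proof does not pass through the
time-dependent Gross--Pitaevskii equation.
\end{abstract}

\maketitle

\section{Introduction}

For large $N$ and small $a>0$, we study the many-body Schr\"odinger equation
\begin{equation}\label{NB}
 |\log\epsilon|\,i\partial_t\Psi=H_N\Psi,\qquad
 H_N=-\sum_{i=1}^N\Delta_{x_i}
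 +\sum_{i<j}\frac1{a^2}V\Big(\frac{x_i-x_j}{a}\Big),
\end{equation}
for $N$ bosons on the torus $\T=\R^3/\mathbb Z^3$. The interaction has
scattering length $a$, and
\[
 \epsilon:=(8\pi aN)^{-1/2}
\]
is the healing length. Equation \eqref{NB} is the standard microscopic model
of a dilute superfluid. Following Onsager and Feynman \cite{Fey}, one expects
its vorticity to be carried by filaments of thickness $\epsilon$ and
circulation $2\pi$. For small $\epsilon$ these should move by the binormal
flow
\begin{equation}\label{BF}
 \partial_t\gamma=\partial_s\gamma\times\partial_{ss}\gamma,
 \qquad|\partial_s\gamma|=1.
\end{equation}

The usual explanation has two steps. One first replaces \eqref{NB} by the
Gross--Pitaevskii equation, which is justified when $N\to\infty$ with
$\epsilon$ fixed \cite{ESY,Pi,BOS,BS}. One then lets $\epsilon\to0$ in that
equation. For the second step, del Pino, Juneman, Musso and Wei \cite{dPJMW}
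recently constructed a family of solutions following any given smooth embedded
solution of \eqref{BF}. The two steps are hard to combine. A filament needs
about $\epsilon^{-2}/|\log\epsilon|$ healing times to travel a unit distance,
and the known error bounds for the first step grow at least exponentially in
the number of healing times. They give no information unless $N$ is
exponentially large in $1/\epsilon$.

Here we pass from \eqref{NB} to \eqref{BF} in a single step, with $N$
polynomial in $1/\epsilon$. The initial state is constrained only through its
mean energy and its mean vorticity. In particular, it need not be a condensate
or have any prescribed correlations.

\subsection{Setup and statement of the main results}

We assume that $V\in C^1_c(\R^3)$ is radial and nonnegative, with $V(0)>0$.
We normalise it by a dilation to have scattering length one. This means that
the solution of $-2\Delta f+Vf=0$ tending to one at infinity equals $1-1/|x|$
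outside a ball $B_{R_0}$ containing the support of $V$. Write
$V_a=a^{-2}V(\cdot/a)$ and $\Lambda=|\log\epsilon|$. All limits are taken along
a sequence of parameters $(N,a)$ such that
\begin{equation}\label{regime}
 \epsilon\longrightarrow0,\qquad N\geq\epsilon^{-\mathsf p}.
\end{equation}
The exponent $\mathsf p$ is an absolute constant fixed in the proof. Thus
\eqref{regime} includes the scaling $a=N^{-1+\kappa}$ for every small
$\kappa>0$.

A \emph{state} is a normalised function $\Psi\in H^1(\mathbb T^{3N})$ which is
symmetric in $x_1,\dots,x_N$. Its density, current and vorticity are
\begin{gather*}
 \rho_\Psi(x_1)=\int|\Psi|^2\,dx_2\cdots dx_N,\qquad
 j_\Psi(x_1)=\im\int\overline\Psi\,\nabla_1\Psi\,dx_2\cdots dx_N,\\
 \omega_\Psi=\frac1{2\pi}\curl j_\Psi .
\end{gather*}
In the regime \eqref{regime} the ground state energy per particle is
$4\pi aN+o(1)=1/(2\epsilon^2)+o(1)$; see \cite{Dy,LY}. A filament of length $L$
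should add $2\pi L\Lambda$ to this. We therefore consider initial states
$\Psi^0$ with
\begin{equation}\label{energy}
 \frac1N\langle\Psi^0,H_N\Psi^0\rangle
 \leq\frac1{2\epsilon^2}+2\pi L\Lambda+o(\Lambda).
\end{equation}
For an oriented curve $\Gamma$ with unit tangent $\tau$, let $[\Gamma]$ be the
vector measure $\tau\,\mathcal H^1|_\Gamma$. Our first result is the
following.

\begin{theorem}\label{thm1}
There is an absolute constant $\mathsf p$ for which the following holds in the
regime \eqref{regime}. Let $\Gamma_t\subset\T$, $0\leq t\leq T$, be a finite
union of disjoint smooth embedded closed curves evolving by \eqref{BF}, with
total length $L$. Let $\Psi^0$ be any states which satisfy \eqref{energy} and
\[
 \omega_{\Psi^0}\longrightarrow[\Gamma_0]\quad\text{in the sense of
 distributions}.
\]
Then the solutions of \eqref{NB} with $\Psi(0)=\Psi^0$ satisfy
\[
 \sup_{0\leq t\leq T}\Big|\int X\cdot\omega_{\Psi(t)}
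 -\int_{\Gamma_t}X\cdot\tau\,ds\Big|\longrightarrow0
\]
for every smooth vector field $X$, and $\rho_{\Psi(t)}\to1$ in $L^1$ uniformly
in $t$. Such initial states exist whenever $\Gamma_0$ is null-homologous.
\end{theorem}

The homological condition is necessary because $\omega_\Psi$ is a curl.
Theorem~\ref{thm1} follows from a second result, which assumes nothing about
the initial vorticity and is not limited by self-intersections. Recall from
\cite{JS} that smooth solutions of \eqref{BF} obey
\[
 \frac d{dt}\int_{\Gamma_t}X\cdot\tau\,ds
 =\int_{\Gamma_t}\big(\partial_tX\cdot\tau
 -D(\curl X):\tau\otimes\tau\big)\,ds .
\]

\begin{theorem}\label{thm2}
Assume \eqref{regime}, let $L\geq0$, and let $\Psi^0$ be any states satisfying
\eqref{energy}. Along a subsequence, $\omega_{\Psi(t)}$ converges in the sense
of distributions, locally uniformly in $t\geq0$, to divergence-free vector
measures $\omega_t=\tau|\omega_t|$ with $|\omega_t|(\T)\leq L$. For every
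smooth vector field $X(x,t)$, the function $t\mapsto\int X\cdot d\omega_t$ is
locally Lipschitz, and for almost every $t$
\begin{equation}\label{weak}
\begin{split}
 \Big|\frac d{dt}\int X\cdot d\omega_t
 -\int\big(\partial_tX\cdot\tau-D(\curl X):\tau\otimes\tau\big)\,
 d|\omega_t|\Big|\qquad\\
 \leq C_V\|D\curl X(t)\|_\infty\big(L-|\omega_t|(\T)\big).
\end{split}
\end{equation}
The constant $C_V$ depends only on $V$.
\end{theorem}

Thus the binormal law holds exactly while the vortex length accounts for the
whole excitation energy. In general, its failure is at most proportional to
the energy stored in other forms. This linear dependence is what allows
Theorem~\ref{thm1} to be deduced by Gronwall's inequality.

\subsection{Related literature}
\leavevmode\par\medskip
\noindent\textit{The dilute Bose gas.}
The time-dependent Gross--Pitaevskii equation was derived from many-body
dynamics by Erd\H os, Schlein and Yau \cite{ESY}. Other proofs and convergence
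rates are given in \cite{Pi,BOS,BS}. For vortices in the ground state of a
rotating gas, see \cite{LS06}. Condensation at low energy in the scaling
$a=N^{-1+\kappa}$ is proved in \cite{ABS}. We use Dyson's lemma \cite{Dy} and
the first-order estimates of Lieb and Yngvason \cite{LY}. We also use the
observation of Lieb and Seiringer \cite{LS02} that the leading energy is
located where two particles are close.

\medskip
\noindent\textit{Vortices in the Gross--Pitaevskii equation.}
The motion of point vortices was established by Colliander and Jerrard
\cite{CJ} and by Lin and Xin \cite{LX}; see also \cite{JSp,dPJM}. The use of
the continuity equation to average out sound goes back to these works. For
filaments, Jerrard \cite{J02} proved convergence for round circles, together
with partial results for general data. The construction of \cite{dPJMW}
applies to every smooth embedded flow, for specially built initial data, and
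also describes the core profile. Sharp lower bounds for the energy of vortices
are due to Sandier \cite{Sa} and Jerrard \cite{J99}; see \cite{JSo} for higher
dimensions.

\medskip
\noindent\textit{Weak binormal flows.}
Jerrard and Smets \cite{JS} introduced generalised solutions of \eqref{BF} and
proved weak--strong uniqueness. We use their extension of the tangent field in
the last step of the proof. Jerrard and Seis \cite{JSe} applied the same
device to Euler flows under a concentration hypothesis. Formulations of
\eqref{BF} that involve an energy defect are studied in \cite{ELS}.

\medskip
\noindent\textit{Limitations.}
The exponent $\mathsf p$ is large and has not been optimised. We do not treat
hard cores or the thermodynamic limit. The measures in Theorem~\ref{thm2} need
not have integer multiplicity, since superpositions of different vortex
configurations are allowed. Nor does \eqref{weak} select a unique continuation
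after two strands meet.

\section{Overview of the proof}\label{overview}

The proof compares the balance law for momentum with a lower bound for the
momentum flux. The flux produced by the filament has size $\Lambda$, while the
total energy per particle has size $\epsilon^{-2}$.

\subsection{The collision energy}

In Section~\ref{energysection} we show that the relative motion of isolated
colliding pairs already costs $1/(2\epsilon^2)$. Everything else has energy
$O(\Lambda)$. In Section~\ref{ensemblesection} a quantum de Finetti theorem
represents the low-momentum part of $\Psi(t)$ by an ensemble of classical
fields $u$. We never show that these fields solve an equation. We only need
that the ensemble obeys one family of momentum identities.

\subsection{A momentum adapted to collisions}

Testing the momentum with a divergence-free field $Y$ deforms colliding pairs,
and so produces stresses of size $\epsilon^{-2}$. In
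Section~\ref{momentumsection} we lift $Y$ to a volume-preserving vector field
on configuration space that moves each isolated close pair almost rigidly. The
collision energy then drops out of the balance law.

\subsection{Quantised circulation and line tension}

In Section~\ref{circulationsection} we write an anisotropic kinetic energy of
the incompressible part of the current as an integral of squared circulations
over ellipses. The formula is of the same type as Crofton's formula and the
Fefferman--de la Llave decomposition \cite{FdL}. Since circulations are nearly
integer multiples of $2\pi$, the inequality $n^2\geq|n|$ for integers gives the
sharp line tension.

\subsection{Removal of sound}

The full current does not satisfy this lower bound, because sound of energy
$\delta$ can change the stress by $\sqrt\delta$. In
Section~\ref{stresssection} we identify the responsible cross term. It arises
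in the momentum identity when $Y$ is a small field that depends on the
density, and therefore vanishes on time average.
Section~\ref{limitsection} passes to the limit.

\subsection{Notation}

Matrices carry the operator norm, and $D$ denotes the spatial derivative. Fix
a radial $\phi\in C_c^\infty(B_1)$ with $\phi\geq0$, $\hat\phi\geq0$ and
$\int\phi=1$, and set $\phi_r=r^{-3}\phi(\cdot/r)$. Let
\[
 \g(z)=\sqrt{1+z^2}-1 .
\]
This function is convex, $1$-Lipschitz, at most $z^2/2$, and comparable to
$\min(z^2,|z|)$. For $u:\T\to\mathbb C$ we write
\[
 \rho=|u|^2,\qquad j=\im(\overline u\nabla u),\qquad
 \mathcal E(u)=\int|\nabla u|^2+\epsilon^{-2}\g(\rho-1).
\]
We work on a fixed interval $[0,T]$. Constants $C$ may depend on $V$, $L$, $T$
and fixed test functions. Exponents of $\epsilon$ are always absolute.

\section{Localisation of the many-body energy}\label{energysection}

This section isolates the energy of colliding pairs and bounds what remains.

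\subsection{Parameters and a spectral cut-off}

We use the parameters
\[
 k=\lceil\epsilon^{-\mathsf p_1}\rceil,\quad K_0=\epsilon^{-\mathsf p_2},\quad
 \eta=\epsilon^{\mathsf p_3},\quad\sigma=\epsilon^{\mathsf p_4},\quad
 \ell=(\eta/N)^{1/3}.
\]
The exponents $\mathsf p_1,\dots,\mathsf p_4,\mathsf p$ are chosen in this
order, each large in terms of its predecessors. An error is called
\emph{negligible} if it is bounded by a positive power of one of
\[
 k^{-1},\quad K_0^{-1},\quad\eta,\quad\sigma,\quad N^{-1},
\]
times fixed negative powers of $\epsilon$ and of the earlier entries in this
list. Only finitely many such errors occur, so we may arrange that all are
$O(\epsilon^3)$, uniformly in time. Note that $\ell\leq N^{-1/3}$ and
$a/\ell\leq N^{-1/3}$.

For two states and a smooth field $Y$, an integration by parts gives
\begin{equation}\label{currentdiff}
 \Big|\int Y\cdot(j_\Psi-j_{\Psi'})\Big|
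 \leq C\|Y\|_{C^1}\|\Psi-\Psi'\|\big(1+\|\nabla_1\Psi\|+\|\nabla_1\Psi'\|\big).
\end{equation}
Replace $\Psi^0$ by its normalised spectral projection onto
$\{H_N\leq N\epsilon^{-6}\}$. This does not increase the mean energy. By
Markov's inequality it changes $\Psi(t)$ by $O(\epsilon^2)$ in $L^2$, and by
\eqref{currentdiff} it does not affect the conclusions. We may therefore
assume that $\Psi(t)$ is a finite combination of eigenfunctions of $H_N$, with
\begin{equation}\label{apriori}
 \|\nabla_1\Psi\|\leq C\epsilon^{-1},\qquad\|H_N\Psi\|\leq N\epsilon^{-6}.
\end{equation}

\subsection{Binary collisions}

When $|x_i-x_j|<2\ell$, let $z_{ij}=x_i-x_j$, let $c_{ij}$ be the midpoint,
and let $d_{ij}$ be the distance from $c_{ij}$ to the nearest of the remaining
particles. With $\nabla_z=\frac12(\nabla_i-\nabla_j)$ and
$\nabla_c=\nabla_i+\nabla_j$, we have $\nabla_zd_{ij}=0$ and
\[
 |\nabla_i\Psi|^2+|\nabla_j\Psi|^2=2|\nabla_z\Psi|^2+\tfrac12|\nabla_c\Psi|^2.
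\]
We call the pair $(i,j)$ \emph{binary} if $|z_{ij}|<\ell$ and $d_{ij}>10\ell$.
Distinct binary pairs are disjoint. A particle is \emph{free} if no other
particle lies within distance $11\ell$. It is \emph{crowded} if it is neither
free nor in a binary pair. Define
\[
 \mathcal H=\frac1N\sum_{i<j}\int_{\{(i,j)\text{ binary}\}}
 2|\nabla_z\Psi|^2+V_a(z_{ij})|\Psi|^2,
\]
and let $S$ be the positive matrix-valued measure on $\T$ given by
\[
 \int F:dS=\re\int_{\{1\text{ free}\}}F(x_1):
 \nabla_1\Psi\otimes\overline{\nabla_1\Psi}.
\]
Then
\begin{equation}\label{split}
 \frac1N\langle\Psi,H_N\Psi\rangle=\mathcal H+\tr S(\T)+\mathcal R .
\end{equation}
Here $\mathcal R\geq0$ collects, per particle, the centre-of-mass kinetic
energy of binary pairs, the kinetic energy of crowded particles, and the
interaction energy of non-binary pairs.

Write $\E_\Psi$ for the expectation with respect to $|\Psi|^2$, and
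$\nu_n=\frac1n\sum_{i\leq n}\delta_{x_i}$. For a probability measure $\nu$ put
\[
 \mathcal V(\nu)=\int\g(\phi_{\epsilon^3}*\nu-1)\,dx\in[0,2].
\]
For fixed $x_2,\dots,x_N$, the first particle fails to be free on a set of
volume at most $C\eta$. H\"older's and Sobolev's inequalities in $x_1$ give
\begin{equation}\label{notfree}
 \E_\Psi\one_{\{1\text{ not free}\}}\leq C\eta^{2/3}\epsilon^{-2},
\end{equation}
which is negligible.

\begin{proposition}\label{energyprop}
Uniformly in time,
\[
 \tr S(\T)+\mathcal R+\epsilon^{-2}\,\E_\Psi\mathcal V(\nu_N)
 \leq2\pi L\Lambda+o(\Lambda).
\]
\end{proposition}

\begin{proof}
Let $U$ be the uniform probability density on $\{\ell/2<|z|<\ell\}$. Dyson's
lemma \cite{Dy}, \cite[Lemma 2.5]{LSSY} states that
\[
 \int_{B_\ell}2|\nabla f|^2+V_a|f|^2\geq8\pi a\int U|f|^2,
 \qquad f\in H^1(B_\ell).
\]
Let $I_i$ be the set of $j\neq i$ such that no particle other than $i$ and $j$
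lies within $11\ell$ of $x_j$. This set does not depend on $x_i$. Applying the
lemma in the variables $z_{ij}$, and using symmetry, we find
\[
 \mathcal H\geq4\pi a\,\E_\Psi\,\mathcal U(x_1),\qquad
 \mathcal U=\sum_{j\in I_1}U(\cdot-x_j)\leq C\ell^{-3}.
\]
Put $\Theta=\phi_\sigma*\phi_\sigma$. Replacing $\mathcal U$ by
$\Theta*\mathcal U$ costs at most
\[
 Ca\ell^{-3}\sigma\|\nabla_1\Psi\|\leq C\epsilon^{-3}\sigma/\eta .
\]
Replacing $\Theta*U$ by $\Theta$ then costs at most $CaN\ell\sigma^{-4}$. Both
errors are negligible.

Let $\nu^{\rm f}=\frac1N\sum_{i\text{ free}}\delta_{x_i}$. Every free particle
$j\neq i$ belongs to $I_i$. Hence, up to negligible errors,
\[
 \mathcal H\geq\frac{4\pi a}N\,\E_\Psi\sum_{i\neq j\text{ free}}\Theta(x_i-x_j)
 \geq\frac1{2\epsilon^2}\E_\Psi\|\phi_\sigma*\nu^{\rm f}\|_2^2-4\pi a\Theta(0).
\]
The last term is negligible. Moreover,
\begin{gather*}
 \|\phi_\sigma*\nu^{\rm f}\|_2^2
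 =1+\|\phi_\sigma*\nu^{\rm f}-1\|_2^2-2\big(1-\nu^{\rm f}(\T)\big),\\
 \mathcal V(\nu_N)\leq\tfrac12\|\phi_\sigma*\nu^{\rm f}-1\|_2^2
 +\big(1-\nu^{\rm f}(\T)\big)+C\sigma\epsilon^{-3}.
\end{gather*}
By \eqref{notfree}, it follows that
$\mathcal H\geq\frac1{2\epsilon^2}+\epsilon^{-2}\E_\Psi\mathcal V(\nu_N)$ up to
a negligible error. Now use \eqref{split}, \eqref{energy} and conservation of
energy.
\end{proof}

Call a pair \emph{close} if $|z_{ij}|\leq R_0a$. Let $N_{\rm b}$ and
$N_{\rm nb}$ be the numbers of binary and non-binary close pairs.

\begin{lemma}\label{closelemma}
We have $\E_\Psi N_{\rm b}\leq C_Va^2N\mathcal H$ and
$\E_\Psi N_{\rm nb}\leq C_Va^2N\mathcal R$.
\end{lemma}

\begin{proof}
Poincar\'e's inequality and $V\not\equiv0$ give
\begin{equation}\label{localP}
 a^{-2}\int_{B_{R_0a}}|f|^2\leq C_V\int_{B_{R_0a}}2|\nabla f|^2+V_a|f|^2 .
\end{equation}
Applied in $z_{ij}$, this proves the first bound.

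Choose $r_0$ with $V\geq V(0)/2$ on $B_{r_0}$. Divide $\T$ into cubes $Q$ of
side comparable to $a$. The $2R_0a$-neighbourhood $Q^*$ of each cube is a union
of $J$ sets of diameter less than $r_0a$, where $J$ depends only on $V$. Let
$n_{ij}$ count the remaining particles within $2R_0a$ of $c_{ij}$.

For non-binary close pairs with $n_{ij}\leq2J$, apply \eqref{localP} in
$z_{ij}$. The two particles are crowded, and each particle belongs to at most
$2J+1$ such pairs. Their expected number is therefore at most
$C_Va^2N\mathcal R$.

A close pair with $n_{ij}>2J$ has its midpoint in a cube for which $Q^*$
contains $n_Q>2J$ particles. This cube accounts for at most $n_Q^2$ pairs. By
Cauchy--Schwarz, at least $n_Q^2/(2J)-n_Q/2\geq n_Q^2/(4J)$ pairs in $Q^*$ are
at distance less than $r_0a$. None of them is binary, and each has interaction
at least $V(0)/(2a^2)$. The sets $Q^*$ have bounded overlap, so summing over
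$Q$ finishes the proof.
\end{proof}

\section{Reduction to an ensemble of classical fields}\label{ensemblesection}

We next express the quantities in the momentum balance as averages over
classical fields. We must allow test fields that depend on the density.

Fix an absolute constant $\mathsf p_0$ as in Proposition~\ref{stressprop}
below; the exponent $\mathsf p_1$ is chosen after it. A field $Y[\nu](x,t)$ is
\emph{admissible} if it is divergence-free in $x$ and
\[
 (t,\nu)\longmapsto Y[\nu](\cdot,t)
\]
is a $C^2$ map from $[0,T]\times H^{-5}(\T)$ to $C^3(\T;\R^3)$, with $C^2$ norm
at most $\epsilon^{-\mathsf p_0}$. Let $Y'[\nu]$ be its derivative in $\nu$.
The map $y\mapsto\delta_y$ is $C^2$ with values in $H^{-5}$, so we may define a
matrix kernel $\mathcal K$ by
\[
 \mathcal K[\nu](x,y)e=Y'[\nu]\big(e\cdot\nabla_y\delta_y\big)(x),
 \qquad e\in\R^3 .
\]
Its columns are divergence-free in $x$. Furthermore,
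\begin{equation}\label{Kidentities}
\begin{split}
 (e\cdot\nabla_l)\,Y[\nu_k](x)&=\tfrac1k\mathcal K[\nu_k](x,x_l)e
 \qquad(l\leq k),\\
 \int\mathcal K[\nu](x,y)j(y)\,dy&=-Y'[\nu](\dv j)(x).
\end{split}
\end{equation}

\begin{proposition}\label{ensembleprop}
There are positive measures $\mu_t$ of mass at most one, carried by
trigonometric polynomials $u$ with $\|u\|_2=1$, with the following properties.
Write $\E_t$ for integration against $\mu_t$. Then
\begin{equation}\label{ensenergy}
 \E_t\,\mathcal E(u)\leq C\Lambda .
\end{equation}
For a fixed smooth function $\zeta$, vector $g$ and field $Z$, and for
admissible $Y$, we have, up to negligible errors,
\begin{gather}
 \E_t\int\zeta^2|g\cdot\nabla u|^2\leq\int\zeta^2\,g\otimes g:dS,
 \label{ensstress}\\
 \E_t\int Z\cdot j=\int Z\cdot j_\Psi,\label{enscurrent}\\
 \re\int\overline{\nabla_{k+1}\Psi}\cdot
 \mathcal K[\nu_k](x_{k+1},x_1)\nabla_1\Psi
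 =-\E_t\int j\cdot Y'[\rho](\dv j).\label{enscross}
\end{gather}
\end{proposition}

\begin{proof}
For $K\in[K_0,2K_0]$, let $P$ project onto frequencies of modulus at most $K$.
Its rank is $d\leq CK^3$. Put $Q=1-P$, $n=k+1$ and $\mathbf P=P_1\cdots P_n$.

\smallskip\noindent\emph{The measure.}
We recall the theorem of Christandl, K\"onig, Mitchison and Renner
\cite{CKMR}. The $n$-body marginal of a density matrix $\Gamma$ on
$\operatorname{Sym}^m(\mathbb C^d)$ lies within $4nd/m$, in trace norm, of
$\int|u^{\otimes n}\rangle\langle u^{\otimes n}|\,d\mu(u)$. Here $\mu$ is the
probability measure on the unit sphere with density proportional to
$\langle u^{\otimes m},\Gamma u^{\otimes m}\rangle$.

Following \cite{LNR}, decompose $\Psi$ according to the number $m$ of
particles in the range of $P$, and trace out the other particles. This gives
positive operators $\Gamma_m$ with total trace one. The $n$-body marginal of
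$\Psi$, compressed by $\mathbf P$, is the sum of the $n$-body marginals of the
$\Gamma_m$ with weights $\binom mn/\binom Nn\leq m/N$. We obtain measures
$\mu_{t,K}$ of mass at most one, continuous in $t$, such that
\begin{equation}\label{dF}
 \Big|\langle\mathbf P\Psi,\mathcal O\,\mathbf P\Psi\rangle
 -\int\langle u^{\otimes n},\mathcal Ou^{\otimes n}\rangle\,d\mu_{t,K}\Big|
 \leq\frac{4nd}N\|\mathbf P\mathcal O\mathbf P\|
\end{equation}
for every $n$-body operator $\mathcal O$. The right-hand side is negligible in
each application below. We let $\mu_t$ be the average of $\mu_{t,K}$ over
$K\in[K_0,2K_0]$.

\smallskip\noindent\emph{Current and stress.}
Since $\|\Psi-\mathbf P\Psi\|^2\leq n\|Q_1\Psi\|^2\leq Cn\epsilon^{-2}K^{-2}$,
equation \eqref{enscurrent} follows from \eqref{dF} and the argument for
\eqref{currentdiff}.

Put $f=g\cdot\nabla_1\Psi$. By \eqref{dF}, the left-hand side of
\eqref{ensstress} is at most the average over $K$ of $\|\zeta P_1f\|^2$, up to
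a negligible error. Since $P$ maps $L^1$ to $L^2$ with norm at most $d^{1/2}$,
\[
 \|P_1(\one_{\{1\text{ not free}\}}f)\|\leq C(d\eta)^{1/2}\|f\|,
\]
which is negligible. The commutator of $P$ with $e^{i\bk\cdot x}$ only involves
frequencies whose modulus is within $|\bk|$ of $K$. Expanding $\zeta$ in a
Fourier series, the average over $K$ of $\|[P,\zeta]h\|^2$ is therefore at most
$CK_0^{-1}\|h\|^2$ for every $h$. Taking $h=\one_{\{1\text{ free}\}}f$ proves
\eqref{ensstress}. In particular $\E_t\|\nabla u\|_2^2\leq C\Lambda$.

\smallskip\noindent\emph{Potential energy.}
By exchangeability,
$\E_\Psi\|\phi_{\epsilon^3}*(\nu_N-\nu_k)\|_2^2\leq C\epsilon^{-9}/k$. Apply
\eqref{dF} to multiplication by $\mathcal V(\nu_k)$, and use Jensen's
inequality in the product state $u^{\otimes n}$. This gives
$\E_t\mathcal V(\rho)\leq\E_\Psi\mathcal V(\nu_N)$ up to a negligible error.
Also $\|\rho-\phi_{\epsilon^3}*\rho\|_1\leq2\epsilon^3\|\nabla u\|_2$.
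Proposition~\ref{energyprop} now yields \eqref{ensenergy}.

\smallskip\noindent\emph{The two-particle term.}
The projection $Q_1$ commutes with every term of $H_N$ except the interactions
of the first particle. For those,
\[
 \re\langle Q_1\Psi,V_a(z_{1j})\Psi\rangle
 \geq-\tfrac14\langle P_1\Psi,V_a(z_{1j})P_1\Psi\rangle\geq-CK^3a .
\]
Thus
$(N-1)\|Q_1\nabla_2\Psi\|^2\leq\|Q_1\Psi\|\,\|H_N\Psi\|+CNK^3a$, and
\eqref{apriori} gives
\begin{equation}\label{second}
 \|Q_1\nabla_2\Psi\|^2\leq C\epsilon^{-7}K^{-1}+CK^3a .
\end{equation}
This is negligible. The same is true for the projections $P',Q'$ with cut-off
$K^{1/2}$.

Abbreviate $\mathcal K=\mathcal K[\nu_k](x_n,x_1)$. This function and its
gradients in $x_1$ and $x_n$ are $O(\epsilon^{-\mathsf p_0})$. Hence
\[
 \|Q_n\mathcal K\nabla_1\Psi\|
 \leq\|\mathcal K\|_\infty\|Q_n'\nabla_1\Psi\|
 +K^{-1}\|\nabla_n(\mathcal KP_n'\nabla_1\Psi)\|
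\]
is negligible, and we may replace $\nabla_n\Psi$ by $P_n\nabla_n\Psi$ in
\eqref{enscross}. Exchanging the roles of $1$ and $n$, we may next replace
$\nabla_1\Psi$ by $P_1\nabla_1\Psi$. By \eqref{second} we may then insert
$\mathbf P$ in both factors and apply \eqref{dF}.

In the product state, $x_2,\dots,x_k$ are independent with law $\rho$. The
expectation of $\|\nu_k-\rho\|_{H^{-5}}$ over these variables is
$O(k^{-1/2})$. Replacing $\nu_k$ by $\rho$ therefore costs at most
$C\epsilon^{-\mathsf p_0}k^{-1/2}\E_t\|\nabla u\|_2^2$. As
$\overline u\nabla u=\frac12\nabla\rho+ij$, we are left with
\[
 \E_t\iint j(x)\cdot\mathcal K[\rho](x,y)j(y)
 +\tfrac14\nabla\rho(x)\cdot\mathcal K[\rho](x,y)\nabla\rho(y)\,dx\,dy .
\]
The second term vanishes because $\dv_x\mathcal K=0$. The first is the
right-hand side of \eqref{enscross}, by \eqref{Kidentities}.
\end{proof}

\section{The momentum balance}\label{momentumsection}

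We now derive a balance law in which the collision energy $\mathcal H$ does
not appear.

\subsection{Lifting a divergence-free field}

Fix a smooth function $\theta:\R\to[0,1]$ equal to one on $(-\infty,1]$ and to
zero on $[2,\infty)$. For a divergence-free field $Y$ on $\T$, set
\[
 \mathcal Z(c,z)=\tfrac13\curl_z\big[\theta(|z|/\ell)\,(DY(c)z)\times z\big].
\]
This field is odd and divergence-free in $z$, and it vanishes for
$|z|\geq2\ell$. Since $DY$ is traceless, it equals $DY(c)z$ for $|z|\leq\ell$.
It satisfies
\[
 \ell^{-1}|\mathcal Z|+|\nabla_z\mathcal Z|\leq C\|DY\|_\infty,\qquad
 |\nabla_c\mathcal Z|\leq C\ell\|D^2Y\|_\infty .
\]
Put $\theta_{ij}=\theta(7-d_{ij}/\ell)$, which is zero for $d_{ij}\leq5\ell$
and one for $d_{ij}\geq6\ell$. The \emph{lift} of $Y$ is the Lipschitz vector
field $\mathcal Y=(\mathcal Y_1,\dots,\mathcal Y_N)$ defined by
\begin{equation}\label{lift}
 \mathcal Y\cdot\nabla=\sum_iY(x_i)\cdot\nabla_i
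 -\sum_{i<j}\theta_{ij}\,\mathcal Z(c_{ij},z_{ij})\cdot\nabla_{z_{ij}} .
\end{equation}
It is divergence-free on $\mathbb T^{3N}$, because $\theta_{ij}$ does not
depend on $z_{ij}$.

Call a pair \emph{active} if $|z_{ij}|<2\ell$ and $d_{ij}>5\ell$. Only active
pairs contribute to \eqref{lift}. They are disjoint, and their midpoints are at
least $4\ell$ apart. In particular
$|\mathcal Y_i-Y(x_i)|\leq C\ell\|DY\|_\infty$. Let
$W=\sum_{i<j}V_a(z_{ij})$.

\begin{lemma}\label{liftlemma}
At almost every configuration,
\[
\begin{split}
 \Big|2\re\Big(D\mathcal Y:\nabla\Psi\otimes\overline{\nabla\Psi}
 -\sum_{i\text{ free}}DY(x_i):\nabla_i\Psi\otimes\overline{\nabla_i\Psi}\Big)
 \Big|+|\mathcal Y\cdot\nabla W|\,|\Psi|^2\\
 \leq C_V\|DY\|_\infty\Big(\sum_{i\text{ crowded}}|\nabla_i\Psi|^2
 +\sum_{\text{binary}}|\nabla_c\Psi|^2+a^{-2}N_{\rm nb}|\Psi|^2\Big)\\
 +C_V\ell\|D^2Y\|_\infty\big(|\nabla\Psi|^2+a^{-2}N_{\rm b}|\Psi|^2\big).
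\end{split}
\]
\end{lemma}

\begin{proof}
Free particles belong to no active pair. For a binary pair, $\theta_{ij}=1$
near the given configuration. The first sum in \eqref{lift} then contributes
\[
 DY(c_{ij}):\big(\tfrac12\nabla_c\Psi\otimes\overline{\nabla_c\Psi}
 +2\nabla_z\Psi\otimes\overline{\nabla_z\Psi}\big)
\]
and the second contributes
$-2DY(c_{ij}):\nabla_z\Psi\otimes\overline{\nabla_z\Psi}$. Both statements hold
up to $C\ell\|D^2Y\|_\infty(|\nabla_i\Psi|^2+|\nabla_j\Psi|^2)$. The relative
terms cancel.

Consider a non-binary active pair. Its particles are crowded. The gradient of
$\theta_{ij}\mathcal Z$ is bounded by
$C\|DY\|_\infty+C\ell\|D^2Y\|_\infty$. It involves only $x_i$, $x_j$ and, when
$d_{ij}<6\ell$, the particle $x_l$ nearest to $c_{ij}$. In that case
$|x_l-x_i|\leq7\ell$, so $l$ is also crowded. Each $l$ occurs for a bounded
number of active pairs. These terms, and the remaining terms from the first
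sum in \eqref{lift}, are therefore controlled as claimed.

Finally, only close pairs contribute to $\mathcal Y\cdot\nabla W$, and
$|z||\nabla V_a(z)|\leq C_Va^{-2}$. A particle of a close pair cannot belong
to a different active pair. Hence
$|\mathcal Y_i-\mathcal Y_j|\leq C\|DY\|_\infty|z_{ij}|$ for every close pair.
If the pair is also binary, then
\[
 |\mathcal Y_i-\mathcal Y_j|=|Y(x_i)-Y(x_j)-DY(c_{ij})z_{ij}|
 \leq C\|D^2Y\|_\infty|z_{ij}|^2 .\qedhere
\]
\end{proof}

\subsection{The balance law}

\begin{proposition}\label{momentumprop}
\textup{(a)} Let $Y(x,t)$ be a fixed smooth divergence-free field. Uniformly
for $0\leq t_1\leq t_2\leq T$,
\[
\begin{split}
 \Big|\Big[\int Y\cdot j_\Psi\Big]_{t_1}^{t_2}
 -\int_{t_1}^{t_2}\Big(\int\partial_tY\cdot j_\Psi
 +\frac2\Lambda\int DY:dS\Big)dt\Big|\qquad\\
 \leq\frac{C_V}\Lambda\int_{t_1}^{t_2}\|DY(t)\|_\infty\mathcal R\,dt+o(1).
\end{split}
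\]
\textup{(b)} Let $Y$ be admissible and vanish for $t$ near $0$ and $T$. Suppose
that $|DY|+|\partial_tY|\leq\Lambda^{-2}$ for all $(\nu,x,t)$. Then
\[
 \int_0^T\E_t\int j\cdot Y'[\rho](\dv j)\,dx\,dt=o(1).
\]
\end{proposition}

\begin{proof}
In both cases, let $\mathcal Y$ be the lift of $Y[\nu_k](\cdot,t)$, and put
$\mathcal P=\frac1N\im\int\overline\Psi\,\mathcal Y\cdot\nabla\Psi$. The
conservation law for the current of \eqref{NB} on $\mathbb T^{3N}$ gives
\begin{equation}\label{virial}
\begin{split}
 \Lambda\frac{d\mathcal P}{dt}={}&
 \frac\Lambda N\im\int\overline\Psi\,\partial_t\mathcal Y\cdot\nabla\Psi
 +\frac1N\re\int\overline\Psi\,\nabla(\dv\mathcal Y)\cdot\nabla\Psi\\
 &+\frac1N\int2\re\big(D\mathcal Y:\nabla\Psi\otimes\overline{\nabla\Psi}\big)
 -\mathcal Y\cdot\nabla W\,|\Psi|^2 .
\end{split}
\end{equation}
By mollification, this holds whenever $\mathcal Y$ and $\dv\mathcal Y$ are
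Lipschitz.

In $\mathcal P$, and in the first term on the right, we may replace
$\mathcal Y_i$ by $Y[\nu_k](x_i)$ with negligible error. The divergence of
$\mathcal Y$ comes only from its dependence on $\nu_k$. By \eqref{Kidentities}
it is the average over $l\leq k$ of the trace of the $l$-th component of the
lift of $\mathcal K[\nu_k](\cdot,x_l)$. Consequently
$|\nabla\dv\mathcal Y|\leq C\epsilon^{-\mathsf p_0}$, and the second term on
the right is $O(N^{-1/2}\epsilon^{-\mathsf p_0-1})$, hence negligible.

Split $D\mathcal Y$ into the part in which $\nu_k$ is held fixed and the part
in which it is differentiated. By Lemmas~\ref{liftlemma} and \ref{closelemma},
the first part and the potential term together contribute
\[
 2\re\int_{\{1\text{ free}\}}DY[\nu_k](x_1):
 \nabla_1\Psi\otimes\overline{\nabla_1\Psi}
\]
with an error at most $C_V\mathcal R\sup_\nu\|DY[\nu](t)\|_\infty$, plus a
negligible one. In case (a) the second part is absent, and integration in time
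proves the assertion.

In case (b), the second part contributes, up to a negligible error,
\[
 \frac2{Nk}\sum_{i\leq N}\sum_{l\leq k}\re\int\overline{\nabla_i\Psi}\cdot
 \mathcal K[\nu_k](x_i,x_l)\nabla_l\Psi .
\]
The terms with $i\leq k$ are negligible. By symmetry and \eqref{enscross}, the
others give $-2\E_t\int j\cdot Y'[\rho](\dv j)$, again up to a negligible
error. The first part is $O(\Lambda^{-1})$ by Proposition~\ref{energyprop}. By
\eqref{notfree},
\[
 \int|\Psi||\nabla_1\Psi|\leq\big(\tr S(\T)\big)^{1/2}+o(1)\leq C\Lambda^{1/2},
\]
so the term containing $\partial_t\mathcal Y$ is $O(\Lambda^{-1/2})$. Since
$\mathcal P(0)=\mathcal P(T)=0$, integrating \eqref{virial} proves (b).
\end{proof}

\section{Lower bounds from quantised circulation}\label{circulationsection}

This section and the next concern a single smooth field $u$ with $\|u\|_2=1$.
Throughout both, we fix a symmetric traceless matrix $A$ with $|A|\leq1/4$, a
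unit vector $\xi$, and a real function $\zeta\in C_c^\infty(\T\times(0,T))$. Set
\[
 G=I+A,\qquad M=\exp(\Lambda^{1/2}),\qquad m=\exp(\Lambda^{1/4}).
\]
We consider a window of length scales $[r,R]$ with
\begin{equation}\label{window}
 R=Mr,\qquad\epsilon\exp(\Lambda^{3/4})\leq r,\qquad R\leq\exp(-\Lambda^{3/4}).
\end{equation}
Let $\Pi$ denote the kernel $\phi_r-\phi_R$, and also convolution with it. By
Newton's theorem, $\Pi=\Delta\Phi$ for a smooth radial function $\Phi$
supported in $B_R$, with $|D^i\Phi|\leq C_ir^{-1-i}$. Split the filtered
current as
\begin{equation}\label{pq}
 \Pi j=p+q,\qquad p=(\Delta\Phi\,I-D^2\Phi)*j=\mathbb P\Pi j,\qquad
 q=\nabla\Phi*\dv j,
\end{equation}
where $\mathbb P$ is the Leray projection. Our aim here is a lower bound for
$p$.

\subsection{An integral-geometric formula}

Let $dn\,de$ be the rotation-invariant probability measure on orthonormal
pairs $(n,e)$. Let $c=c(n,e,\varrho)$ be the ellipse centred at the origin in
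the plane $n^\perp$, oriented by $n$, with semi-axes $\sqrt3\varrho$ along $e$
and $\varrho/\sqrt3$ along $n\times e$. It encloses the area $\pi\varrho^2$.
Define
\[
 h(n,e)=2+4Ae\cdot e-2An\cdot n>0,\qquad
 d\lambda(c)=\frac{h(n,e)}{2\pi^2}\,dn\,de\,\frac{d\varrho}{\varrho^3},
\]
with $\lambda$ restricted to $mr\leq\varrho\leq R/m$. For a vector field $f$,
let
\[
 \mathcal Tf(x,c)=\oint_{x+c}f ,
\]
regarded as an element of $L^2(dx\,d\lambda)$. Note that
$\mathcal T\mathbb P=\mathcal T$.

\begin{lemma}\label{crofton}
For $f\in L^2(\T;\R^3)$,
\[
 \|\mathcal Tf\|^2\leq\int G\,\mathbb Pf\cdot\mathbb Pf,\qquad
 \|\mathcal T(f-\Pi f)\|\leq Cm^{-1/2}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Fix a frequency $\bk\neq0$. Put $w=n\times\bk/|n\times\bk|$ and
$\kappa^2=3(\bk\cdot e)^2+\frac13(\bk\cdot n\times e)^2$. By Stokes' theorem,
the corresponding Fourier coefficient of $\mathcal Tf(\cdot,c)$ has modulus
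\[
 2\pi\varrho\,\frac{|J_1(\varrho\kappa)|}\kappa\,|n\times\bk|\,
 |w\cdot\hat f(\bk)|,
\]
where $J_1$ is the Bessel function. Let $\psi$ be the angle from $w$ to $e$.
Then
\[
 \int_0^\infty J_1(\varrho)^2\frac{d\varrho}\varrho=\frac12,\qquad
 \frac{|n\times\bk|^2}{\kappa^2}=\frac3{5-4\cos2\psi}
 =1+\sum_{l\geq1}2^{1-l}\cos2l\psi .
\]
We can write $h=2-4An\cdot n+4A^\circ e\cdot e$, where $A^\circ$ is the
traceless part of $A$ on $n^\perp$. Integrating over all $\varrho>0$, and then
over $e$, gives
\begin{equation}\label{symbol}
 \int\big(2+2Aw\cdot w-3An\cdot n\big)\,|w\cdot\hat f(\bk)|^2\,dn .
\end{equation}

Choose axes with $\bk$ parallel to $e_3$, and let $A'$ be the restriction of
$A$ to $\bk^\perp$, so that $\tr A'=-A_{33}$. The vector $w$ is uniformly
distributed on the unit circle of $\bk^\perp$. For given $w$, the mean of
$An\cdot n$ is $-\frac23Aw\cdot w-\frac13A_{33}$. The weight in \eqref{symbol}
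may therefore be replaced by $2+4Aw\cdot w+A_{33}$. The means of $w\otimes w$
and $(Aw\cdot w)\,w\otimes w$ are $\frac12I$ and $\frac18(2A'-A_{33}I)$. Hence
\eqref{symbol} is the quadratic form $I+A'$ evaluated on the component of
$\hat f(\bk)$ in $\bk^\perp$. Restricting the range of $\varrho$ only decreases
the integral, which proves the first inequality.

For the second, use $J_1(\varrho)^2\leq C\min(\varrho^2,\varrho^{-1})$ and
$\int|n\times\bk|^{-1}dn\leq C/|\bk|$. The symbol of $\mathcal T^*\mathcal T$ is
then at most
\[
 C\min\big\{(R|\bk|/m)^2,\,(mr|\bk|)^{-1}\big\}.
\]
On the other hand,
$|1-\hat\Pi(\bk)|^2\leq Cr|\bk|+C(R|\bk|)^{-2}$. The product of the two is at
most $C/m$.
\end{proof}

Define
\[
 \bv=\bv_{A,\xi}=\int\sgn(n\cdot\xi)\,n\,h(n,e)\,dn\,de .
\]
The mean of $h$ over $e$ is $2-4An\cdot n$. Also
$\int|n\cdot\xi|\,dn=\frac12$ and
$\int|n\cdot\xi|\,An\cdot n\,dn=\frac18A\xi\cdot\xi$. Therefore
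\begin{equation}\label{tension}
 \bv_{A,\xi}\cdot\xi=1-\tfrac12A\xi\cdot\xi,\qquad\bv_{0,\xi}=\xi .
\end{equation}

\subsection{The energy in one window}

The lower bound must survive the removal of a small exceptional set.

\begin{lemma}\label{windowlemma}
Assume \eqref{window} and $\mathcal E(u)\leq\Lambda^4$. Let
$\mathcal B\subset\T$ have measure at most $r^2/m$. For small $\epsilon$,
\[
 \int_{\T\setminus\mathcal B}\zeta^2\,Gp\cdot p
 \geq\log(M/m^2)\int\zeta^2\,\bv\cdot\curl j-m^{-1/5}.
\]
\end{lemma}

\begin{proof}
Call an error \emph{small} if it is $O(\Lambda^Cm^{-1/4})$.

\smallskip\noindent\emph{Truncation.}
Let $\tilde u=u/\max(1,|u|)$, let $\tilde\jmath$ be its current, and put
$\tilde p=\mathbb P\Pi\tilde\jmath$. Since $(\rho-1)^2/\rho\leq C\g(\rho-1)$ for
$\rho\geq1$,
\[
 \|\tilde\jmath\|_2\leq\Lambda^2,\qquad
 \|j-\tilde\jmath\|_1\leq C\epsilon\Lambda^4,\qquad
 \|p-\tilde p\|_1\leq CM^3\epsilon\Lambda^4 .
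\]
Add the set $\{|p-\tilde p|>1/r\}$ to $\mathcal B$. By \eqref{window} we still
have $|\mathcal B|\leq2r^2/m$. Outside $\mathcal B$, the squared $L^2$ norm of
$p-\tilde p$ is at most $CM^3\Lambda^4\epsilon/r$. It therefore suffices to
prove the inequality for $\tilde p$ and $\tilde\jmath$, up to small errors.

\smallskip\noindent\emph{Quantisation.}
Let $\mathcal C=\mathcal T\tilde\jmath$. We claim that
\begin{equation}\label{quantised}
 \dist\big(\mathcal C(x,c),2\pi\mathbb Z\big)
 \leq C\epsilon\oint_{x+c}\big(|\nabla u|^2+\epsilon^{-2}\g(\rho-1)\big)\,ds .
\end{equation}
This is trivial unless the right-hand side is small. In that case $|\tilde u|$
is close to one at some point of the ellipse, whose length exceeds $\epsilon$.
By Cauchy--Schwarz, the variation of $|\tilde u|-|\tilde u|^3/3$ along the
ellipse is also small. Hence $|\tilde u|\geq1/2$ there. Writing
$\tilde u=|\tilde u|e^{i\varphi}$, the circulation differs from a multiple of
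$2\pi$ by $\oint(|\tilde u|^2-1)\,d\varphi$. This gives \eqref{quantised}.

Let $\varsigma=2\pi\sgn\mathcal C$ if $|\mathcal C|>\pi$, and $\varsigma=0$
otherwise. Then $|\varsigma|\leq2|\mathcal C|$ and
\[
 2\varsigma\mathcal C-\varsigma^2
 \geq2\pi|\mathcal C|-2\pi\dist(\mathcal C,2\pi\mathbb Z).
\]
By \eqref{quantised}, the integral of the last distance against
$dx\,d\lambda$ is at most $C\Lambda^4\epsilon/r$. By Stokes' theorem and the
smoothness of $\zeta$,
\[
 \int\zeta^2\mathcal C(x,c)\,dx
 =\pi\varrho^2\Big(\int\zeta^2\,n\cdot\curl\tilde\jmath+O(R\Lambda^2)\Big).
\]
Using $|\mathcal C|\geq\sgn(n\cdot\xi)\,\mathcal C$, we obtain, up to a small
error,
\begin{equation}\label{mainterm}
 \iint\zeta^2(2\varsigma\mathcal C-\varsigma^2)\,dx\,d\lambda
 \geq\log(M/m^2)\int\zeta^2\,\bv\cdot\curl\tilde\jmath .
\end{equation}

\smallskip\noindent\emph{Duality.}
Let $\mathbb P_G$ be the projection onto divergence-free fields which is
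orthogonal for the inner product $\int Gf\cdot f'$. Put
$f=\one_{\T\setminus\mathcal B}\,\zeta\tilde p$. By Lemma~\ref{crofton},
\begin{equation}\label{duality}
 \int Gf\cdot f\geq\|\mathcal T\mathbb P_Gf\|^2
 \geq2\langle\zeta\varsigma,\mathcal T\mathbb P_Gf\rangle-\|\zeta\varsigma\|^2 .
\end{equation}
We have $\|\mathcal T^*(\zeta\varsigma)\|_2\leq C\|\varsigma\|\leq C\Lambda^2$.
Since $|\varsigma|\leq2\pi$, we also have
$\|\mathcal T^*(\zeta\varsigma)\|_\infty\leq C/r$. The operator $\mathbb P_G^*$
is a Calder\'on--Zygmund multiplier, so
\[
 \|\mathbb P_G^*\mathcal T^*(\zeta\varsigma)\|_4\leq C\Lambda r^{-1/2}.
\]
Replacing $f$ by $\zeta\tilde p$ in the pairing in \eqref{duality} thus costs at
most $C\Lambda r^{-1/2}|\mathcal B|^{1/4}\Lambda^2$, which is small.

Next, $\dv(\zeta\tilde p)=\nabla\zeta\cdot\tilde p$ and
$|\hat\Pi(\bk)|\leq CR|\bk|$. Hence
\[
 \|\mathbb P_G(\zeta\tilde p)-\zeta\tilde p\|_2\leq C\|\tilde p\|_{H^{-1}}
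 \leq CR\Lambda^2 .
\]
The oscillation of $\zeta$ over each ellipse is $O(R)$, which gives
\[
 \|\mathcal T(\zeta\tilde p)-\zeta\mathcal T\tilde p\|
 \leq CR\Lambda^{1/2}\|\tilde p\|_2 .
\]
Finally, $\|\mathcal T\tilde p-\mathcal C\|\leq Cm^{-1/2}\Lambda^2$ by
Lemma~\ref{crofton}. The right-hand side of \eqref{duality} therefore equals
the left-hand side of \eqref{mainterm}, up to a small error.
\end{proof}

\section{A corrected lower bound for the stress}\label{stresssection}

We now add the contributions of all windows and account for the compressible
part $q$ in \eqref{pq}.

\begin{proposition}\label{stressprop}
There is an absolute constant $\mathsf p_0$ with the following property. For
fixed $A$, $\xi$, $\zeta$ and small $\epsilon$, there are a number
$\Lambda'=(1+o(1))\Lambda$ and a field $Y$ satisfying the hypotheses of
Proposition~\ref{momentumprop}\textup{(b)} such that
\[
\begin{split}
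 \int\zeta^2\,G\nabla u\cdot\overline{\nabla u}
 \geq{}&\Lambda'\int\zeta^2\,\bv\cdot\curl j
 +2\int j\cdot Y'[\rho](\dv j)\\
 &-o(1)\big(1+\mathcal E(u)\big),
\end{split}
\]
uniformly in $t$ and in smooth $u$ with $\|u\|_2=1$.
\end{proposition}

\subsection{The density-dependent field}

Put $r_b=\epsilon\exp(\Lambda^{3/4})(mM)^{b-1}$ and $R_b=Mr_b$ for
$1\leq b\leq B$, where $B$ is the largest integer allowed by \eqref{window}.
Then
\[
 \Lambda':=B\log(M/m^2)=(1+o(1))\Lambda .
\]
A subscript $b$ refers to the $b$-th window, and is omitted when only one
window is involved. Write $G=\sum_{\alpha=1}^3g_\alpha\otimes g_\alpha$ with
$|g_\alpha|\leq2$. For a vector $f$, let $f_\alpha=g_\alpha\cdot f$.

Let $\omega_R$ be the periodisation of the probability density proportional to
$e^{-|x|/R}$. Its values at points a distance $O(R)$ apart are comparable. A
kernel which is supported in $B_{2R}$ and bounded by $r^{-3}$ is at most
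$CM^3\omega_R$. With $r'=M^{-7}r$, define for $\nu\in H^{-5}$
\[
 \mathcal D=\omega_R*\g(\phi_{r'}*\nu-1),\qquad
 \chi=\theta(M^{14}\mathcal D),\qquad\beta=\nabla\Phi*\nu .
\]
Choose a smooth odd function $F_0$ with $|F_0|\leq2$, $0\leq F_0'\leq1$, and
$F_0'=1$ on $[-1,1]$, which is constant outside a bounded interval. Set
$F(z)=M^{-25}r\,F_0(M^{25}z/r)$, and define
\begin{equation}\label{Ydef}
 Y[\nu]=\sum_{b=1}^B\mathbb P\Pi_b
 \Big(\zeta^2\chi_b\sum_\alpha F_b(\beta_{b,\alpha})\,g_\alpha\Big).
\end{equation}
All length scales and thresholds in this formula lie between $\epsilon$ and
$1$. The functions $\g$, $\theta$, $F_0$ have bounded derivatives of every
positive order. Hence $Y$ is admissible, with an absolute exponent
$\mathsf p_0$. The kernel of $\mathbb P\Pi$ and its gradient have $L^1$ norms
at most $CM^3$ and $CM^3/r$. Therefore
\[
 |DY|+|\partial_tY|\leq CBM^{-22}\leq\Lambda^{-2}.
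\]

From now on we take $\nu=\rho$. If $\mathcal D(x)\leq2M^{-14}$, Jensen's
inequality gives
\begin{equation}\label{gooddensity}
 \omega_R*|\phi_{r'}*\rho-1|(x)\leq CM^{-7},\qquad\omega_R*\rho(x)\leq C .
\end{equation}
For such $x$ and any Lipschitz function $\psi$ supported in $B_R(x)$, comparing
$\psi$ with $\phi_{r'}*\psi$ yields
\begin{equation}\label{discrepancy}
 \Big|\int\psi\,(\rho-1)\Big|
 \leq CR^3M^{-7}\big(\|\psi\|_\infty+r\|\nabla\psi\|_\infty\big).
\end{equation}

\subsection{Almost orthogonality of the windows}

The current $j$ is not controlled in $L^2$ by $\nabla u$, since $\rho$ may be
large. The cut-offs $\chi_b$ restore the sharp inequality.

\begin{lemma}\label{bessel}
Uniformly in $u$ and $t$,
\[
 \sum_b\int\zeta^2\chi_b\,G\,\Pi_bj\cdot\Pi_bj
 \leq\int\zeta^2\,G\nabla u\cdot\overline{\nabla u}+o(1)\|\nabla u\|_2^2 .
\]
\end{lemma}

\begin{proof}
Fix $\alpha$, and put
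\[
 h_b=\zeta\chi_b\Pi_bj_\alpha,\qquad w_b=\Pi_bh_b,\qquad w=\sum_bw_b,\qquad
 I=\sum_b\int\zeta^2\chi_b(\Pi_bj_\alpha)^2 .
\]
Then $\sum_b\|h_b\|_2^2\leq I$ and $I=\int j_\alpha\sum_b\Pi_b(\zeta h_b)$. By
\eqref{gooddensity},
\[
 \int\rho\,|\Pi_b(\zeta h_b)-\zeta w_b|^2\leq CR_b^2M^6\|h_b\|_2^2 .
\]
Since $|j_\alpha|\leq\rho^{1/2}|g_\alpha\cdot\nabla u|$, it follows that
\begin{equation}\label{Ibound}
 I\leq\|\zeta\,g_\alpha\cdot\nabla u\|_2\Big(\int\rho w^2\Big)^{1/2}
 +o(1)\|\nabla u\|_2\,I^{1/2}.
\end{equation}

We have $|\hat\Pi_b(\bk)|\leq\min\{1,CR_b|\bk|,C(r_b|\bk|)^{-1}\}$ and
$r_{b+1}=mR_b$. Thus $\sum_b\hat\Pi_b^2\leq1+C/m$, and consequently
$\int w^2\leq(1+C/m)I$.

For $b\leq b'$, write
\[
 \int(\rho-1)w_bw_{b'}
 =\int h_b(x)\int\Pi_b(y-x)\,w_{b'}(y)\,(\rho(y)-1)\,dy\,dx .
\]
On $B_{R_b}(x)$ we have
$|w_{b'}|+r_b|\nabla w_{b'}|\leq CM^3\,\omega_{R_{b'}}*|h_{b'}|(x)$. Applying
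\eqref{discrepancy} to the inner integral bounds the whole expression by
$CM^{-1}\|h_b\|_2\|h_{b'}\|_2$. As $B\leq\Lambda$, we conclude that
$\int\rho w^2\leq(1+o(1))I$. Insert this in \eqref{Ibound} and sum over
$\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stressprop}]
In each window, let
\[
 \mathcal B=\{x:\omega_R*\g(\rho-1)(x)>M^{-60}\}.
\]
Outside $\mathcal B$, Jensen's inequality gives $\mathcal D\leq CM^{-60}$ and
\[
 |\beta|=|\nabla\Phi*(\rho-1)|\leq CM^3r\,\omega_R*|\rho-1|\leq CM^{-27}r .
\]
Hence $\chi=1$ and $F'(\beta_\alpha)=1$ there. Since $0\leq F'\leq1$,
\begin{equation}\label{pointwise}
\begin{split}
 \chi\,G\,\Pi j\cdot\Pi j
 &\geq\chi\sum_\alpha F'(\beta_\alpha)(p_\alpha+q_\alpha)^2\\
 &\geq\one_{\T\setminus\mathcal B}\,Gp\cdot p
 +2\chi\sum_\alpha F'(\beta_\alpha)p_\alpha q_\alpha .
\end{split}
\end{equation}

Suppose first that $\mathcal E(u)\leq\Lambda^4$. Then
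$|\mathcal B|\leq M^{60}\epsilon^2\Lambda^4\leq r^2/m$, and
Lemma~\ref{windowlemma} gives
\begin{equation}\label{allwindows}
 \sum_b\int_{\T\setminus\mathcal B_b}\zeta^2\,Gp_b\cdot p_b
 \geq\Lambda'\int\zeta^2\,\bv\cdot\curl j-o(1)\big(1+\mathcal E(u)\big).
\end{equation}
If $\mathcal E(u)>\Lambda^4$, the same inequality is trivial. Indeed,
$\|j\|_1\leq\mathcal E(u)^{1/2}$, so the first term on the right is
$O(\mathcal E(u)/\Lambda)$.

It remains to identify the last term in \eqref{pointwise}. Let a dot denote the
derivative with respect to $\nu$ in the direction $\dv j$. By \eqref{pq} we
have $\dot\beta=q$, and so \eqref{Ydef} gives
\[
 \int j\cdot Y'[\rho](\dv j)=\sum_b\sum_\alpha\int\zeta^2
 \big(\chi F'(\beta_\alpha)q_\alpha p_\alpha
 +\dot\chi F(\beta_\alpha)p_\alpha\big).
\]
In the second term we use
\[
 |\dot\chi|\leq CM^{21}r^{-1}\,\omega_R*|j|,\qquad|F|\leq2M^{-25}r,\qquad
 |p|\leq CM^3\,\omega_R*|j| .
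\]
Where $\dot\chi\neq0$, \eqref{gooddensity} implies
$(\omega_R*|j|)^2\leq C\omega_R*|\nabla u|^2$. The second term therefore
contributes at most $CBM^{-1}\|\nabla u\|_2^2$. Multiply \eqref{pointwise} by
$\zeta^2$, integrate, and sum over $b$. Together with \eqref{allwindows} and
Lemma~\ref{bessel}, this proves the proposition.
\end{proof}

\section{Passing to the limit}\label{limitsection}

We first prove Theorem~\ref{thm2}. We then deduce the convergence in
Theorem~\ref{thm1} and construct the initial states.

\subsection{The weak law of motion}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By a diagonal argument it suffices to work on $[0,T]$. Integrate the
inequality of Proposition~\ref{stressprop} against $\mu_t\,dt$. The term
containing $Y'$ is $o(1)$ by Proposition~\ref{momentumprop}(b). Using
\eqref{ensenergy}--\eqref{enscurrent}, we obtain
\begin{equation}\label{finiteN}
 2\pi\Lambda'\int_0^T\!\!\int\zeta^2\,\bv_{A,\xi}\cdot\omega_\Psi\,dt
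 \leq\int_0^T\!\!\int\zeta^2\,G:dS\,dt+o(\Lambda).
\end{equation}

Take $A=0$ and use both signs of $\xi$. Every smooth function of $x$ is a
difference of two squares of smooth functions. So \eqref{finiteN} and
Proposition~\ref{energyprop} bound a weighted time average of
$\int X\cdot\omega_\Psi$, for each smooth $X(x)$.
Proposition~\ref{momentumprop}(a) with $Y=\curl X$ shows that this function of
time is Lipschitz up to a uniform $o(1)$ error. By the Banach--Steinhaus and
Arzel\`a--Ascoli theorems, a subsequence of $\omega_{\Psi(t)}$ converges in the
sense of distributions, uniformly in $t$, to a weakly continuous
divergence-free family $\omega_t$.

By Proposition~\ref{energyprop} we may also assume that
$S\,dt/(2\pi\Lambda)\rightharpoonup\overline S_t\,dt$ as measures, and that
$\mathcal R/(2\pi\Lambda)\rightharpoonup\overline{\mathcal R}$ weakly-$*$ in
$L^\infty(0,T)$. The limits satisfy
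\begin{equation}\label{budget}
 \tr\overline S_t(\T)+\overline{\mathcal R}(t)\leq L
 \qquad\text{for almost every }t .
\end{equation}
In the limit, \eqref{finiteN} says that
$\bv_{A,\xi}\cdot\omega_t\,dt\leq(I+A):\overline S_t\,dt$ as measures. The case
$A=0$ shows that $\omega_t$ is a measure with
$|\omega_t|\leq\tr\overline S_t$ for almost every $t$. By continuity,
$|\omega_t|(\T)\leq L$ for all $t$.

Now use a countable dense set of pairs $(A,\xi)$, and take Radon--Nikodym
derivatives with respect to $\tr\overline S_t$. We may then choose $\xi=\tau$
at almost every point. By \eqref{tension},
\[
 \big(1-\tfrac12A\tau\cdot\tau\big)|\omega_t|
 \leq\tr\overline S_t+A:\overline S_t .
\]
This holds pointwise for all symmetric traceless $A$ with $|A|\leq1/4$. Hence,
for every divergence-free field $Y$,
\begin{equation}\label{defect}
 \Big|\int DY:\big(2\,d\overline S_t+\tau\otimes\tau\,d|\omega_t|\big)\Big|
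 \leq8\|DY\|_\infty\big(\tr\overline S_t(\T)-|\omega_t|(\T)\big).
\end{equation}
Finally, the limit of Proposition~\ref{momentumprop}(a) with $Y=\curl X$ is
\[
 \Big|\frac d{dt}\int X\cdot d\omega_t-\int\partial_tX\cdot d\omega_t
 -2\int DY:d\overline S_t\Big|
 \leq C_V\|DY\|_\infty\overline{\mathcal R}(t).
\]
Combining this with \eqref{defect} and \eqref{budget} proves \eqref{weak}.
\end{proof}

\subsection{Convergence to the smooth flow}

The following lemma is due to Jerrard and Smets \cite{JS}. We include its
short proof. Near $\Gamma_t$, write $x=\gamma(s,t)+y$ with
$y\perp\tau_*:=\partial_s\gamma(s,t)$. Choose a smooth nonincreasing function
$f:[0,\infty)\to[0,1]$ with $f(z)=1-z$ near zero. Take its support so small
that
\[
 X(x,t)=f(|y|^2)\,\tau_*
\]
is smooth when extended by zero.

\begin{lemma}\label{calibration}
There is a constant $C$ such that, for all unit vectors $\xi$,
\[
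 |\partial_tX\cdot\xi-D(\curl X):\xi\otimes\xi|\leq C(1-X\cdot\xi)
 \quad\text{on }\T\times[0,T].
\]
\end{lemma}

\begin{proof}
We have $1-X\cdot\xi\geq c\min\{1,|y|^2+|\xi-\tau_*|^2\}$. It therefore
suffices to show that the left-hand side vanishes to second order at $y=0$,
$\xi=\tau_*$. Put $h=1-\gamma_{ss}\cdot y$, so that $\nabla s=\tau_*/h$. For
small $y$,
\[
 Y:=\curl X=h^{-1}f\,\tau_*\times\gamma_{ss}+2\tau_*\times y .
\]
Differentiating $Y\cdot\tau_*=0$ in a direction $v$ gives
\[
 \tau_*\cdot\partial_vY=-h^{-1}(Y\cdot\gamma_{ss})(v\cdot\tau_*)
 =2h^{-1}(y\cdot\gamma_t)(v\cdot\tau_*).
\]
Since $\partial_tX\cdot\tau_*=2y\cdot\gamma_t$, the expression in the lemma is
$O(|y|^2)$ when $\xi=\tau_*$. At $y=0$, its derivative in $\xi$ in a direction
$v\perp\tau_*$ is $v\cdot(\partial_tX-\partial_{\tau_*}Y)$. This vanishes,
because both $\partial_tX$ and $\partial_{\tau_*}Y$ equal
$\tau_*\times\gamma_{sss}$ there.
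\end{proof}

\begin{proof}[Proof of the convergence in Theorem~\ref{thm1}]
Let $\omega_t$ be any limit given by Theorem~\ref{thm2}, and set
\[
 \mathcal F(t)=L-\int X\cdot d\omega_t
 =\big(L-|\omega_t|(\T)\big)+\int(1-X\cdot\tau)\,d|\omega_t| .
\]
Both terms on the right are nonnegative. By \eqref{weak} and
Lemma~\ref{calibration}, $|\mathcal F'|\leq C\mathcal F$. Since
$\omega_0=[\Gamma_0]$, we have $\mathcal F(0)=0$, and hence
$\mathcal F\equiv0$.

It follows that $|\omega_t|(\T)=L$, and that $\omega_t$ is supported on
$\Gamma_t$ and directed along $\tau_*$. Being divergence-free, it has constant
density on each component. Apply \eqref{weak} to the part of $X$ that is
supported near a single component. The right-hand side vanishes, and so does
the integral over $|\omega_t|$, by Lemma~\ref{calibration}. The flow \eqref{BF}
preserves the length of that component, so its density is constant in time.
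Thus $\omega_t=[\Gamma_t]$. As the limit is unique, the whole sequence
converges.

Finally, Jensen's inequality and Proposition~\ref{energyprop} give
$\mathcal V(\rho_\Psi)\leq C\epsilon^2\Lambda$. By \eqref{apriori},
$\|\rho_\Psi-\phi_{\epsilon^3}*\rho_\Psi\|_1\leq C\epsilon^2$. Therefore
$\|\rho_\Psi-1\|_1\leq C\epsilon\Lambda^{1/2}$.
\end{proof}

\subsection{Construction of the initial states}

\begin{proof}[End of the proof of Theorem~\ref{thm1}]
Suppose that $\Gamma_0$ is null-homologous. The Pontryagin--Thom construction
applied to a Seifert surface gives a smooth map
$e^{i\varphi}:\T\setminus\Gamma_0\to S^1$. Near $\Gamma_0$, its phase is the
polar angle in a suitable oriented normal frame. Let $u$ be the
$L^2$-normalised multiple of
$\min\{1,\dist(x,\Gamma_0)/\epsilon\}\,e^{i\varphi}$. Then $|u|\leq2$,
$|\nabla u|\leq C/\epsilon$, $\curl j\to2\pi[\Gamma_0]$, and
\begin{equation}\label{trialu}
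 \int|\nabla u|^2+\frac{\rho^2}{2\epsilon^2}
 =\frac1{2\epsilon^2}+2\pi L\Lambda+O(1).
\end{equation}

Let $f_a$ be the scattering solution for $V_a$. Put $\ell_0=N^{-2/3}$ and
$f=\min\{1,f_a/f_a(\ell_0)\}$. The standard bounds
$1-a/|x|\leq f_a\leq1$ and $|\nabla f_a|\leq a/|x|^2$ \cite{LSSY}, together
with an integration by parts, give
\[
 \int(1-f^2)\leq Ca\ell_0^2,\qquad\int|\nabla f|\leq Ca\ell_0,\qquad
 \int2|\nabla f|^2+V_af^2=\frac{8\pi a}{1-a/\ell_0}.
\]
Define the Jastrow state
\[
 \Psi^0=Z^{-1}\prod_{i<j}f(x_i-x_j)\prod_iu(x_i),
\]
where $Z$ normalises it. Fix $x_1$, and integrate $\prod_{i<j}f(x_i-x_j)^2$
against $\rho(x_2)\cdots\rho(x_N)$. The result lies between
$1-CN^2a\ell_0^2$ and $1$, and $N^2a\ell_0^2\leq\epsilon^{-2}N^{-1/3}$ is
negligible. Hence $1-Z^2$ and $\|j_{\Psi^0}-j\|_1$ are negligible, and
$\omega_{\Psi^0}\to[\Gamma_0]$.

Expanding the gradient and using $0\leq f\leq1$, we find
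\[
\begin{split}
 \frac{Z^2}N\langle\Psi^0,H_N\Psi^0\rangle\leq{}&\int|\nabla u|^2
 +\frac N2\iint\big(2|\nabla f|^2+V_af^2\big)(x-y)\,\rho(x)\rho(y)\\
 &+C\epsilon^{-1}Na\ell_0+C(Na\ell_0)^2 .
\end{split}
\]
The last two terms are negligible. Since $|\nabla\rho|\leq C/\epsilon$, the
term with the double integral equals $\int\rho^2/(2\epsilon^2)$ up to a
negligible error. Thus \eqref{trialu} implies \eqref{energy}, which completes
the proof.
\end{proof}

\end{document}
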